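\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\boldsymbol k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\oK}{\overline K}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\st}{st}
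\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A signature theorem for wrapped Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a signature formula for the wrapped Fukaya category of a Weinstein manifold with an orientable stable polarization. The $L$-theory class of the diagonal bimodule comes from $K$-theory, and its leading term is the Calabi--Yau class. For a large class of fundamental groups, we deduce that the chains on the based loop space of a Poincar\'e complex can define such a category only if the total surgery obstruction of the complex is torsion. This gives Calabi--Yau algebras of finite type which are not wrapped Fukaya categories of this kind. It also shows that a Farrell--Jones Poincar\'e duality group of dimension at least five whose group ring is such a category is the fundamental group of a closed aspherical manifold.
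\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected Weinstein manifold of finite type and dimension $2n>0$. We call $X$ \emph{polarized} if it is equipped with an orientable Lagrangian subbundle of $TX\oplus\C^d$ for some $d$. Examples include cotangent bundles of orientable manifolds and smooth affine complete intersections. Let $\cW(X)$ denote the category of perfect modules over the wrapped Fukaya category of $X$. Coefficients are in $\Z$, and the grading and signs are those given by the polarization.

The category $\cW(X)$ is of finite type and smooth $n$-Calabi--Yau. Asplund \cite{Asp} realized relative Ginzburg algebras as Chekanov--Eliashberg dg-algebras, and raised the problem of doing so for non-trivial potentials. Behind this lies the question of which Calabi--Yau algebras of finite type come from Weinstein manifolds. It is a noncommutative analogue of asking which Poincar\'e complexes come from manifolds. We show that the signature theorem, which obstructs the classical problem, obstructs the symplectic one too.

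A Calabi--Yau class $\theta\in\HH_n(\cA)$ is a symmetric self-duality of the diagonal bimodule of $\cA$. It therefore has a class $\sigma(\cA,\theta)$ in the rationalized $L$-theory $\cL_n(\cA)$ of perfect bimodules (Definition~\ref{dfn:L}). Put $\oK(\cA)=K(\cA)\otimes_{K(\Z)}\Q$, where $K$ denotes connective algebraic $K$-theory. There are natural maps
\[
\tr\colon\oK_j(\cA)\to\HH_j(\cA)\otimes\Q,\qquad q_i\colon\oK_j(\cA)\to\cL_{j+4i}(\cA),
\]
see Section~\ref{sec:K}.

\begin{thm}\label{thm:signature}
Let $X$ be a polarized Weinstein manifold of dimension $2n$. There is a Calabi--Yau class $\theta\in\HH_n(\cW(X))$ and there are classes $\kappa_i\in\oK_{n-4i}(\cW(X))$ for $0\le i\le n/4$ such that
\[
\sigma(\cW(X),\theta)=\sum_{i}q_i(\kappa_i)\qquad\text{and}\qquad\tr(\kappa_0)=\theta .
\]
\end{thm}

The conclusion is a property of the category alone. The classes $\kappa_i$ play the part of the homology $L$-classes of a manifold. The simplest consequence is that the signature of a module depends linearly on its dimension vector.

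\begin{cor}\label{cor:modules}
Let $n=4m$. There is a class $\kappa\in K_0(\cW(X))\otimes\Q$ with the following property. For every proper module $E\colon\cW(X)\to\Perf\Q$, the signature of the form defined by $\theta$ on $\Ext^{2m}(E,E)$ equals $\chi(E(\kappa))$.
\end{cor}

Now let $P$ be a connected finite oriented Poincar\'e complex of dimension $n>0$ with fundamental group $\pi$. The dg-algebra $C_\ast(\varOmega P)$ is of finite type, and the constant loops give it a strong smooth $n$-Calabi--Yau structure, cf.\ \cite{BD}. If $P$ is a smooth manifold, then $\Perf C_\ast(\varOmega P)\cong\cW(T^\ast P)$ \cite{Abo,GPS}. In that case the Mishchenko--Ranicki symmetric signature $\sigma(P)\in L_n(\Z\pi)\otimes\Q$ satisfies the signature theorem
\begin{equation}\label{eq:hirzebruch}
\sigma(P)=A\Big([P]+\sum_{i>0}\ell_i\Big)\quad\text{for some }\ell_i\in H_{n-4i}(P;\Q),
\end{equation}
where $A$ is the assembly map. For general $P$, condition \eqref{eq:hirzebruch} holds if and only if Ranicki's total surgery obstruction $s(P)\in\mathbb S_n(P)$ is torsion (Lemma~\ref{lma:tso}).

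We call $\pi$ a \emph{Farrell--Jones group} if the $K$- and $L$-theoretic Farrell--Jones conjectures hold for $\pi$ and for its wreath products with finite groups. Hyperbolic groups, finite-dimensional CAT(0) groups, solvable groups and lattices in connected Lie groups are examples \cite{Luck}.

\begin{thm}\label{thm:poincare}
Assume one of the following.
\begin{enumerate}
\item[(a)] The group $\pi$ is a torsion-free Farrell--Jones group, and either its center is trivial or the image of $[P]$ in $H_n(\pi;\Q)$ is non-zero.
\item[(b)] The group $\pi$ is finite of odd order and $\chi(P)\neq0$.
\end{enumerate}
If $\Perf C_\ast(\varOmega P)\cong\cW(X)$ for some polarized Weinstein manifold $X$, then $s(P)$ is torsion.
\end{thm}

\begin{rmk}
Nothing is assumed about the dimension or the homotopy type of $X$, which need not contain a closed exact Lagrangian. The equivalence is not assumed to respect generators or Calabi--Yau structures.
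\end{rmk}

\begin{cor}\label{cor:groups}
Let $\pi$ be a Farrell--Jones group such that $B\pi$ is a finite oriented Poincar\'e complex of dimension $n\ge5$. If $\Perf\Z\pi\cong\cW(X)$ for a polarized Weinstein manifold $X$, then $\pi$ is the fundamental group of a closed aspherical topological manifold.
\end{cor}
\begin{proof}
By the Farrell--Jones conjecture the periodic assembly map of $\pi$ is an isomorphism. Hence $\mathbb S_n(B\pi)\cong H_n(B\pi;L_0(\Z))\cong\Z$, see \cite[Section 25]{Ran}. Theorem~\ref{thm:poincare}(a) gives $s(B\pi)=0$. For $n\ge5$ this means that $B\pi$ is homotopy equivalent to a closed topological manifold \cite[Theorem 17.4]{Ran}.
\end{proof}

\begin{cor}\label{cor:examples}
For $n=4$ and for every $n\ge6$ there is a connective dg-algebra of finite type over $\Z$, with a strong smooth $n$-Calabi--Yau structure, which is not Morita equivalent to the wrapped Fukaya category of any polarized Weinstein manifold.
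\end{cor}
\begin{proof}
Wall constructed finite oriented Poincar\'e $4$-complexes with $\pi=\Z/3$ whose signature is not multiplicative in the universal cover \cite[Section 5]{Wall1}. They have $\chi=2+b_2\neq0$. They violate \eqref{eq:hirzebruch}, which for finite $\pi$ says that $\sigma(P)$ is induced from the trivial group.

For $n\ge6$, let $N\subset T^n$ be the boundary of a regular neighborhood of the $2$-skeleton, so that $\pi_1N=\Z^n$. By Wall realization \cite[Theorems 5.8 and 6.5]{Wall2} there is a normal cobordism from the identity of $N$ to a homotopy equivalence $N'\to N$, with fundamental group $\Z^n$ and surgery obstruction $E_8\otimes\sigma(T^n)$. Cut $T^n$ along $N$, insert this cobordism, and reglue by the homotopy equivalence. We get a Poincar\'e complex $P$ with a degree one map $P\to T^n$ that is an isomorphism on $\pi_1$. It has
\[
\sigma(P)=\sigma(T^n)+8\sigma(T^n)=9A[T^n].
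\]
The assembly map of $\Z^n$ is injective, so \eqref{eq:hirzebruch} fails. In both cases Theorem~\ref{thm:poincare} applies to $C_\ast(\varOmega P)$.
\end{proof}

\subsection{Related results}
As far as we know, earlier work on the realization problem does not use $L$-theory. The closest results are the following.
\begin{itemize}
\item Realizations of Ginzburg algebras and their relatives appear in \cite{Asp,KL,Li}. The Calabi--Yau property of wrapped Fukaya categories is due to Ganatra \cite{Gan}. Bai--C\^ot\'e \cite{BC} obtain constraints on Weinstein manifolds from the Rouquier dimension.
\item The local Calabi--Yau structure on an arboreal skeleton is due to Shende--Takeda \cite{ST}, and our $\theta$ is their class. We do not compare it with Ganatra's. Shende \cite{She} combined it with \cite{AEN,GPS} to study the assembly map in Hochschild homology. We apply the same geometric input to $L$-theory.
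\item The principle that local Poincar\'e duality lifts the symmetric signature through assembly is Ranicki's \cite{Ran}. Section~\ref{sec:diagrams} extends the categorical form of his construction \cite{Lur,CDH1} from constant to varying coefficients.
\item In commutative derived geometry, Bouaziz--Grojnowski \cite{BG} consider the self-dual cotangent complex of a shifted symplectic scheme from the viewpoint of Witt theory. The class $\sigma(\cA,\theta)$ is a noncommutative counterpart. It differs from the signatures of pairings on Hochschild homology studied by Abuaf \cite{Abu}.
\item Corollary~\ref{cor:groups} concerns Wall's question of whether Poincar\'e duality groups are manifold groups. A counterexample in dimension four has been announced in \cite{OAI}.
\end{itemize}

\subsection{Outline of the proof}
\begin{enumerate}
\item Show that $\cL$ is an additive invariant. On a category with a full exceptional collection it is then a sum of shifts of $\oK$.
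\item Write $\cW(X)$ as a colimit of such categories over a triangulated arboreal skeleton.
\item Use local duality to lift $\sigma(\cW(X),\theta)$ to the colimit of the local $L$-spectra. The components of the lift give the classes $\kappa_i$, and $\kappa_0$ is read off at the smooth points of the skeleton.
\item For Theorem~\ref{thm:poincare}, push the formula forward to $\Z\pi$. Then recover the ordinary $L$-theory of $\pi$ from that of bimodules, using the wreath product $\pi\wr C_2$.
\end{enumerate}

\subsection{Future directions}
We expect the classes $\kappa_i$ to be induced by the Hirzebruch $L$-classes of the polarization, but we neither prove nor use this. We have no result for Weinstein manifolds without a polarization, or for fundamental groups with $2$-torsion. The main open question is whether the condition of Theorem~\ref{thm:signature} is rationally sufficient for realization in some stable range.

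\section{The \texorpdfstring{$L$}{L}-theory of bimodules}

Gradings are homological and all functors are derived. Unless stated otherwise, a category is a small idempotent complete stable $\infty$-category, linear over $\Z$ or over a field $\kk$. We identify a dg-algebra with its category of perfect modules.

\subsection{Pairings}
A \emph{pairing} on $\cC$ is a symmetric biexact functor $B$ from $\cC\times\cC$ to chain complexes. It is \emph{perfect} if for every $M$ we have $B(M,-)\cong\hom(DM,-)$ for some object $DM$, and the canonical map $DDM\to M$ is an equivalence.

Over $\Q$, the functor $M\mapsto B(M,M)^{hC_2}$ makes $\cC^{\mathrm{op}}$ a Poincar\'e $\infty$-category in the sense of \cite{CDH1}. We write $L(\cC,B)$ for its \emph{rationalized} $L$-spectrum. A pair $(M,\phi)$ defines an element of $L_n(\cC,B)$ if $\phi\in H_nB(M,M)$ is $C_2$-invariant and the associated map $DM[n]\to M$ is an equivalence. Since $2$ is invertible, the hermitian structure is determined by the duality $D$. We use the following facts from \cite{CDH2,Lur}.
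\begin{enumerate}
\item[(L1)] A Verdier sequence of duality preserving functors gives a fiber sequence of $L$-spectra.
\item[(L2)] If the duality exchanges the two pieces of a semiorthogonal decomposition, then the $L$-spectrum vanishes.
\item[(L3)] $L$ preserves filtered colimits, and $L(\cC,B[d])\cong L(\cC,B)[d]$.
\end{enumerate}

Let $\Bim(\cA)=\Perf(\cA^{\mathrm{op}}\otimes\cA)$. It is generated by the objects $x\boxtimes y$, with
\begin{equation}\label{eq:hom}
\hom(x\boxtimes y,x'\boxtimes y')=\hom(x',x)\otimes\hom(y,y').
\end{equation}
It carries the perfect pairing $B(M,N)=\HH(\cA,M\otimes_\cA N)$. The duality is the bimodule dual, and $D(x\boxtimes y)=y\boxtimes x$. A functor $f\colon\cA\to\cA'$ gives a duality preserving induction functor $f_!\colon\Bim(\cA)\to\Bim(\cA')$.

\begin{dfn}\label{dfn:L}
Put $\cL(\cA)=L(\Bim(\cA\otimes\Q),B)$. If $\cA$ is smooth, a \emph{Calabi--Yau class} is an element $\theta\in\HH_n(\cA)=H_nB(\cA,\cA)$ for which $D\cA[n]\to\cA$ is an equivalence. We let $\sigma(\cA,\theta)\in\cL_n(\cA)$ be the class of the pair $(\cA,\theta)$.
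\end{dfn}

The involution on $B(\cA,\cA)=\HH(\cA)$ is part of the circle action, so $\theta$ is automatically invariant. The group $\cL_j(\Z)$ is $\Q$, via the signature, if $4$ divides $j$, and it vanishes otherwise.

\subsection{Comparison with \texorpdfstring{$K$}{K}-theory}\label{sec:K}
A functor from $\Z$-linear categories to spectra is an \emph{additive invariant} if it preserves filtered colimits and sends semiorthogonal decompositions to direct sums.

\begin{lma}\label{lma:additive}
The functor $\cL$ is an additive invariant.
\end{lma}
\begin{proof}
Filtered colimits are preserved by (L3). Let $\cA=\langle\cA_1,\cA_2\rangle$ with $\hom(\cA_2,\cA_1)=0$, and work over $\Q$. Then $\Bim(\cA)$ has a semiorthogonal decomposition into four pieces $\cC_{ij}$, generated by the objects $x\boxtimes y$ with $x\in\cA_i$ and $y\in\cA_j$. We have $D\cC_{ij}=\cC_{ji}$.

By \eqref{eq:hom}, the pieces $\cC_{11}$ and $\cC_{22}$ are completely orthogonal. So $\Bim(\cA_1)\times\Bim(\cA_2)$ is a full subcategory closed under $D$. Also by \eqref{eq:hom}, there are no morphisms from $\cC_{12}$ to the other three pieces. The images of $\cC_{12}$ and $\cC_{21}$ thus form a semiorthogonal decomposition of the Verdier quotient, and $D$ exchanges them. Apply (L2) and (L1).
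\end{proof}

\begin{lma}\label{lma:tate}
\begin{enumerate}
\item Let $F$ be an additive invariant with values in rational spectra such that $\pi_\ast F(\Z)$ is concentrated in even degrees. For each $u\in\pi_jF(\Z)$ there is a natural map $\oK[j]\to F$ that sends $1\in\oK_0(\Z)$ to $u$. As $u$ runs through a homogeneous basis, the sum of these maps is an equivalence on every category with a full exceptional collection.
\item Let $S$ be $\Q$ or the integral group ring of a finite group. Then $\oK_0(S)$ is spanned by $[S]$, and $\oK_j(S)=0$ for even $j\neq0$.
\end{enumerate}
\end{lma}
\begin{proof}
Let $R=K(\Z)\otimes\Q$. By Borel \cite{Bor}, the groups $\pi_{>0}R$ lie in odd degrees. The bar spectral sequence shows that $\Q\otimes_R\Q$ has homotopy in even degrees only. Hence the $R$-module $\Q$ is obtained from $R$ by attaching cells of even dimension.

The universal additive invariant $U$ satisfies $\hom(U(\Z),U(\cA))\cong K(\cA)$ \cite{BGT,HSS}. Therefore $F(\Z)$ is an $R$-module, and there is a natural map
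\[
K(\cA)\otimes_{K(\Z)}F(\Z)\to F(\cA).
\]
It is an equivalence for $\cA=\Z$, and by additivity whenever $\cA$ has a full exceptional collection. The map $u\colon R[j]\to F(\Z)$ extends over $\Q[j]$, because the obstructions lie in the odd homotopy groups of $F(\Z)$. A basis thus splits $F(\Z)$ into shifts of $\Q$ as an $R$-module. This proves (1).

In (2), the space $K_0(S)\otimes\Q$ is spanned by $[S]$, and $K_j(S)\otimes\Q=0$ for even $j>0$ \cite{Swan,Bor,Kuk}. The map $R\to K(S)\otimes\Q$ is injective on homotopy, by the localization sequence for $\Q$ and by the augmentation for a group ring. So its cofiber has homotopy in odd degrees only. Since $\Q$ has even cells, this remains true after applying $-\otimes_R\Q$.
\end{proof}

We define $q_i\colon\oK[4i]\to\cL$ by the element of signature one in $\cL_{4i}(\Z)$. We define $\tr\colon\oK\to\HH\otimes\Q$ by $1\in\HH_0(\Z)$.

\subsection{Group rings}
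Identify $\Q\pi$-bimodules with modules over $\Q[\pi\times\pi]$. The pairing $B$ is then the one associated with the anti-involution $(g,h)\mapsto(h^{-1},g^{-1})$. On the diagonal subgroup this is the standard anti-involution. Induction along the diagonal thus gives a map
\[
\delta\colon L_n(\Z\pi)\otimes\Q=L_n(\Q\pi)\otimes\Q\longrightarrow\cL_n(\Z\pi).
\]

\begin{lma}\label{lma:injective}
The map $\delta$ is injective if $\pi$ is a torsion-free Farrell--Jones group, or if $\pi$ is finite of odd order.
\end{lma}
\begin{proof}
Let $G=\pi\wr C_2=(\pi\times\pi)\rtimes\langle t\rangle$. The above anti-involution is the restriction of $x\mapsto t\bar xt$, where $x\mapsto\bar x$ is the standard one on $\Q G$. If a form $\phi$ is hermitian for $x\mapsto t\bar xt$, then $t\phi$ is hermitian for $x\mapsto\bar x$. Induction followed by multiplication by $t$ therefore gives a map $w\colon\cL_n(\Z\pi)\to L_n(\Q G)\otimes\Q$. The diagonal subgroup commutes with $t$, and
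\[
w\delta(\phi)=\Ind_{\pi\times C_2}^G(\phi\otimes\langle t\rangle).
\]
Here $\langle t\rangle$ is the rank one form over $\Q C_2=\Q\times\Q$ with signatures $(1,-1)$. We show that $w\delta$ is injective.

Let $\pi$ be torsion-free. Every non-trivial finite subgroup of $G$ is conjugate to $C_2$. The space $E\pi\times E\pi$ is a classifying space for proper actions of $G$, and its singular set is $G\times_{\pi\times C_2}E\pi$. After inverting $2$, the Farrell--Jones conjecture in $L$-theory may be stated with the family of finite subgroups \cite{LR}. So $L(\Q G)$ is the equivariant $L$-homology of $E\pi\times E\pi$, and $L(\Q\pi)\cong B\pi_+\wedge L(\Q)$. By excision, the cofiber of the assembly map $BG_+\wedge L(\Q)\to L(\Q G)$ depends only on the singular set, and is
\[
B\pi_+\wedge\operatorname{cofib}\big(BC_{2+}\wedge L(\Q)\to L(\Q C_2)\big).
\]
The second factor is rationally a copy of $L(\Q)$, generated by $\langle t\rangle$. Hence $w\delta$ followed by the projection to this cofiber is an isomorphism.

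Let $\pi$ be finite of odd order. The rational $L$-groups of a finite group vanish in odd degrees, and in even degrees they are detected by the character of the multisignature \cite[Chapter 13A]{Wall2}. The character of $\phi\otimes\langle t\rangle$ at $(h,h)t$ is twice the character of $\phi$ at $h$. If $(h,h)t$ and $(g,g)t$ are conjugate in $G$, then squaring shows that $h^2$ and $g^2$ are conjugate in $\pi$. As the order is odd, $h$ and $g$ are conjugate. By the formula for induced characters, the character of $w\delta(\phi)$ at $(g,g)t$ is a positive multiple of the character of $\phi$ at $g$.
\end{proof}

We also record the rational meaning of the total surgery obstruction.

\begin{lma}\label{lma:tso}
The element $s(P)$ is torsion if and only if \eqref{eq:hirzebruch} holds.
\end{lma}
\begin{proof}
By \cite[Sections 15--17]{Ran}, $s(P)$ is the image of the visible signature of $P$ in the exact sequence
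\[
H_n(P;\mathbb L^\bullet)\to VL^n(P)\to\mathbb S_n(P),
\]
where $\mathbb L^\bullet$ is connective symmetric $L$-theory. The quadratic group $L_n(\Z\pi)$ maps to $VL^n(P)$ with relative term $H_n(P;\widehat{\mathbb L}^\bullet)$. The spectrum $\widehat{\mathbb L}^\bullet$ has $\pi_0=\Z$ and finite higher homotopy groups. Since symmetrization is a rational isomorphism, we get
\[
VL^n(P)\otimes\Q\cong(L_n(\Z\pi)\otimes\Q)\oplus H_n(P;\Q).
\]
The visible signature corresponds to $(\sigma(P),[P])$. An element $(\ell_i)_{i\ge0}$ of $H_n(P;\mathbb L^\bullet)\otimes\Q=\bigoplus_{i\ge0}H_{n-4i}(P;\Q)$ maps to $(A\sum_i\ell_i,\ell_0)$.
\end{proof}

\section{Local duality on an arboreal skeleton}

\subsection{Diagrams over a simplicial complex}\label{sec:diagrams}
Let $T$ be a finite simplicial complex. A \emph{diagram} over $T$ is a functor on the poset of its non-empty simplices, with an arrow $\tau\to\rho$ whenever $\rho$ is a face of $\tau$. The colimit of a diagram $F$ of chain complexes or spectra is filtered by the skeleta of $T$, with graded pieces $F_\tau[\dim\tau]$. For a diagram of abelian groups it is the simplicial chain complex $C_\ast(T;F)$.

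Let $\cA$ be a diagram of $\kk$-linear categories. Write $\iota$ for any of its functors and $B_\tau$ for the pairing on $\Bim(\cA_\tau)$.

\begin{dfn}
Let $\cS(T,\cA)$ be the category of sections of the diagram $\Bim(\cA)$. An object is a family $M_\tau\in\Bim(\cA_\tau)$ with coherent maps $\iota_!M_\tau\to M_\rho$ for $\rho\subset\tau$. We give it the pairing
\[
B(M,N)=\colim_\tau B_\tau(M_\tau,N_\tau).
\]
Given compatible functors $\iota\colon\cA_\tau\to\cC$, the \emph{assembly functor} $a\colon\cS(T,\cA)\to\Bim(\cC)$ is $a(M)=\colim_\tau\iota_!M_\tau$.
\end{dfn}

The maps $\iota_!M_\tau\to a(M)$ give a natural map of pairings $B(M,N)\to B(aM,aN)$.

\begin{lma}\label{lma:sections}
The pairing on $\cS(T,\cA)$ is perfect, and $a$ is duality preserving. If $\tau$ is a maximal simplex of dimension $d$, then extension by zero and evaluation at $\tau$ form a Verdier sequence of duality preserving functors
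\begin{equation}\label{eq:verdier}
\cS(T\smallsetminus\tau,\cA)\to\cS(T,\cA)\to(\Bim(\cA_\tau),B_\tau[d]).
\end{equation}
\end{lma}
\begin{proof}
Let $\tau$ be any simplex, let $d=\dim\tau$ and let $x\in\Bim(\cA_\tau)$. Let $s_\tau x$ be the section with value $x$ at $\tau$ and zero elsewhere. Let $p_\tau x$ be the section with value $\iota_!x$ on the faces of $\tau$ and zero elsewhere. The objects $s_\tau x$ generate $\cS(T,\cA)$ under extensions. We have
\[
\hom(p_\tau x,N)=\hom(x,N_\tau),\qquad
\hom(s_\tau x,N)=\colim_{\rho\subset\tau}\hom(\iota_!x,N_\rho)[-d].
\]
For the second formula, consider the $(d+1)$-cube $\rho\mapsto\hom(\iota_!x,N_\rho)$, with zero at $\rho=\varnothing$. The left hand side is its total fiber, which is its total cofiber shifted by $-d-1$. The total cofiber is the displayed colimit shifted by $1$.

By definition $B(s_\tau x,N)=B_\tau(x,N_\tau)[d]$ and $B(p_\tau x,N)=\colim_{\rho\subset\tau}B_\rho(\iota_!x,N_\rho)$. Comparing with the formulas above gives
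\begin{equation}\label{eq:dual}
D(s_\tau x)=p_\tau(Dx)[-d],\qquad D(p_\tau x)=s_\tau(Dx)[-d].
\end{equation}
So $DM$ exists for every $M$, and $D$ preserves the sections supported on any subcomplex.

If $\tau$ is maximal, there is a quotient map $B(M,N)\to B_\tau(M_\tau,N_\tau)[d]$. By \eqref{eq:dual}, evaluation at $\tau$ commutes with the dualities. It has the fully faithful left adjoint $p_\tau$ and the kernel $\cS(T\smallsetminus\tau,\cA)$, so \eqref{eq:verdier} is a Verdier sequence.

To see that $DDs_\tau x\to s_\tau x$ is an equivalence, we may replace $T$ by the closure $\bar\tau$, in which $\tau$ is maximal. Both sides are concentrated at $\tau$ by \eqref{eq:dual}, and there the map is the biduality equivalence of $x$. Finally, $a(s_\tau x)=\iota_!x[d]$ and $a(p_\tau x)=\iota_!x$. So \eqref{eq:dual} shows that $a$ commutes with the dualities on generators, and hence everywhere.
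\end{proof}

\begin{lma}\label{lma:locality}
Let $\kk=\Q$. There is an equivalence
\[
\colim_\tau\cL(\cA_\tau)\cong L(\cS(T,\cA)),
\]
natural for inclusions of subcomplexes. Under it, $a$ induces the canonical map $\colim_\tau\cL(\cA_\tau)\to\cL(\cC)$.
\end{lma}
\begin{proof}
First consider a constant diagram with value $\cC$. Suppose that $T'$ is obtained from $T$ by removing a maximal simplex $\tau$ and a free face $\rho$ of codimension one. The quotient $\cS(T,\cC)/\cS(T',\cC)$ is the category of arrows $M_\tau\to M_\rho$ in $\Bim(\cC)$. It has a semiorthogonal decomposition into the arrows $x\to0$ and the identity arrows. These are exchanged by the duality, by \eqref{eq:dual}. So an elementary collapse does not change the $L$-spectrum, by (L1) and (L2). A simplex collapses to a vertex, and therefore
\begin{equation}\label{eq:simplex}
a\colon L(\cS(\bar\tau,\cC))\to\cL(\cC)\quad\text{is an equivalence.}
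\end{equation}

Now let $\cA$ be arbitrary. For $\rho\subset\tau$, induction and extension by zero give a duality preserving functor $\cS(\bar\rho,\cA_\tau)\to\cS(T,\cA)$, whose source has constant coefficients $\cA_\tau$. These functors define a map from the coend
\begin{equation}\label{eq:coend}
\int^\tau L(\cS(\bar\tau,\cA_\tau))\longrightarrow L(\cS(T,\cA)).
\end{equation}
By \eqref{eq:simplex}, the coend is $\colim_\tau\cL(\cA_\tau)$. The functors commute with assembly, so the composite of \eqref{eq:coend} with $a$ is the canonical map.

We show that \eqref{eq:coend} is an equivalence for all $\cA$ by induction on the number of simplices. Let $\tau$ be maximal, of dimension $d$. On the left hand side, the cofiber of the map induced by $T\smallsetminus\tau\subset T$ is the cofiber of
\[
\colim_{\rho\subsetneq\tau}L(\cS(\bar\rho,\cA_\tau))\to L(\cS(\bar\tau,\cA_\tau)).
\]
By the inductive hypothesis for $\partial\tau$, the source is $L(\cS(\partial\tau,\cA_\tau))$. By \eqref{eq:verdier}, evaluation at $\tau$ identifies this cofiber with $\cL(\cA_\tau)[d]$. It does the same for the cofiber on the right hand side. This completes the induction.
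\end{proof}

\subsection{The diagram of a Weinstein manifold}
Suppose that every $\cA_\tau$ has a full exceptional collection over $\Z$. Then $\HH(\cA_\tau)$ is the free abelian group $K_0(\cA_\tau)$ in degree zero, so
\[
\colim_\tau\HH(\cA_\tau)=C_\ast(T;K_0).
\]
Let $x$ and $y$ be proper modules over $\cA_\rho\otimes\kk$. Their restrictions to the categories $\cA_\tau$ with $\tau\supset\rho$ define a constructible sheaf $\mathcal Hom(y,x)$ on the open star $\st\rho$. Given $\theta\in H_n(T;K_0\otimes\kk)$, we may compose morphisms, take traces and evaluate on $\theta$. This gives a pairing
\begin{equation}\label{eq:local}
\hom_{\cA_\rho}(x,y)\otimes\varGamma_c(\st\rho;\mathcal Hom(y,x))\to\kk[-n].
\end{equation}
We call $\theta$ \emph{locally non-degenerate} if all these pairings are perfect.

The next statement collects all the symplectic geometry that we use.

\begin{thm}[\cite{AEN,GPS,Nad,ST}]\label{thm:input}
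Let $X$ be a polarized Weinstein manifold of dimension $2n$. There is a finite $n$-dimensional simplicial complex $T$ and a diagram $\cA$ of $\Z$-linear categories over $T$ with the following properties.
\begin{enumerate}
\item There is an equivalence $\colim_\tau\cA_\tau\cong\cW(X)$.
\item Every $\cA_\tau$ has a full exceptional collection, possibly empty. If $\dim\tau=n$, then $\cA_\tau\cong\Perf\Z$.
\item For every field $\kk$, the space $H_n(T;K_0\otimes\kk)$ is one-dimensional, and its non-zero elements are locally non-degenerate.
\end{enumerate}
\end{thm}
\begin{proof}
We indicate where each part is found; see also \cite{She}. A stable polarization of a Weinstein manifold comes from a polarization. By the main theorem of \cite{AEN}, after a Weinstein homotopy $X$ has a positive arboreal skeleton $\mathfrak c$ with smooth boundary. The polarization defines a constructible cosheaf of categories of compact microlocal sheaves on $\mathfrak c$ \cite{NS}. Its global sections are $\cW(X)^{\mathrm{op}}$ by \cite[Theorem 1.4]{GPS}. Its costalks are categories of perfect representations of tree quivers, or zero \cite{Nad}. Let $T$ be a triangulation compatible with the strata, and let $\cA_\tau^{\mathrm{op}}$ be the sections over $\st\tau$. This gives (1) and (2). Passing to opposite categories does not affect (3).

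Let $\mathcal{HH}$ be the sheafified Hochschild homology over $\kk$ of the sheaf of proper modules, and let $\omega$ be the dualizing complex of $\mathfrak c$. By \cite[Section 1.4]{ST}, on each arboreal local model there is an isomorphism $\mathcal{HH}\cong\omega[-n]$, unique up to a scalar, and the pairings \eqref{eq:local} that it induces are perfect. The obstruction to gluing these isomorphisms is a class in $H^1(\mathfrak c;\pm1)$. It is shown there that this class vanishes for Legendrians in the cosphere bundle of an orientable manifold.

The cosheaf on $\mathfrak c$ is defined by embedding a disk bundle over $\mathfrak c$ as a Legendrian in $S^\ast\R^N$. This bundle is stably inverse to the polarization, hence orientable. So the obstruction vanishes for $\mathfrak c$ as well. By Verdier duality,
\[
H_n(T;K_0\otimes\kk)=H^n(\mathfrak c;\mathcal{HH})^\vee=\Hom(\mathcal{HH},\omega[-n])\cong\Hom(\omega,\omega)=H^0(\mathfrak c;\kk)=\kk,
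\]
and the non-zero elements are the isomorphisms.
\end{proof}

The diagonal bimodules of the categories $\cA_\tau$ are perfect. With the natural maps between them they form a section $\varDelta$, and $B(\varDelta,\varDelta)=C_\ast(T;K_0)$.

\begin{lma}\label{lma:diagonal}
Let $(T,\cA)$ be as in Theorem~\ref{thm:input}, and extend scalars to a field $\kk$. The assembly $a(\varDelta)$ is the diagonal bimodule of $\cW(X)$. If $\theta$ is locally non-degenerate, then the map $D\varDelta[n]\to\varDelta$ defined by $\theta$ is an equivalence.
\end{lma}
\begin{proof}
The category of all modules over $\cW(X)$ is the limit of the categories of all modules over the $\cA_\tau$. Hence $\hom_{\cW(X)}(x,y)=\lim_\tau\hom_{\cA_\tau}(x,y)$ for all modules $x$ and $y$. In other words, $a(\varDelta)\to\cW(X)$ induces an equivalence on maps into every bimodule $\Hom_{\kk}(x,y)$. These bimodules include the linear duals of the representable ones, so the map is an equivalence.

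For the second claim, fix $\rho$ and proper $\cA_\rho$-modules $x$ and $y$, and put $Y=\Hom_{\kk}(x,y)$. Let $\check Y$ be the section whose value at $\tau\supset\rho$ is the restriction of $Y$ to $\cA_\tau$, and which is zero elsewhere. Its values are perfect, because each $\cA_\tau$ is smooth and proper. It is a right Kan extension, so $\hom(M,\check Y)=\hom(M_\rho,Y)$ for all $M$. In particular
\[
\hom(\varDelta,\check Y)=\hom_{\cA_\rho}(x,y).
\]
On the other hand, $\hom(D\varDelta,\check Y)=B(\varDelta,\check Y)$ is the cellular complex with terms
\[
\HH(\cA_\tau,Y)[\dim\tau]=\hom_{\cA_\tau}(y,x)^\vee[\dim\tau],\qquad\tau\supset\rho .
\]
This is the linear dual of $\varGamma_c(\st\rho;\mathcal Hom(y,x))$. The map $\hom(\varDelta,\check Y)\to B(\varDelta,\check Y)[-n]$ sends $u$ to $B(\mathrm{id},u)(\theta)$, so it is adjoint to \eqref{eq:local}. Thus the cone of $D\varDelta[n]\to\varDelta$ at $\rho$ has no maps to any $Y$. The bimodules $Y$ generate $\Bim(\cA_\rho)$, so the cone vanishes.
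\end{proof}

\section{Proof of the main theorems}

\subsection{The signature formula}

\begin{proof}[Proof of Theorem~\ref{thm:signature}]
Let $(T,\cA)$ be as in Theorem~\ref{thm:input}. Since $\dim T=n$, the group $H_n(T;K_0)$ is the kernel of a map of finitely generated free abelian groups. It has rank one. Let $\theta$ be a generator.

The kernel is a direct summand, so $\theta$ is non-zero over every prime field, and hence locally non-degenerate over every prime field. On an $n$-simplex $\tau$ the pairing \eqref{eq:local} is a multiple of the coefficient $\theta_\tau\in K_0(\Z)=\Z$. So no prime divides $\theta_\tau$, and
\begin{equation}\label{eq:unit}
\theta_\tau=\pm1 .
\end{equation}

We also write $\theta$ for the image in $\HH_n(\cW(X))$. By Lemmas~\ref{lma:sections} and~\ref{lma:diagonal}, the map $D\cW(X)[n]\to\cW(X)$ is an equivalence over every prime field. A complex of abelian groups that is acyclic after derived tensor product with every prime field is acyclic. So $\theta$ is a Calabi--Yau class over $\Z$.

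Now work over $\Q$. The involution on $\HH_0(\cA_\tau)$ is trivial, so $\theta\in H_nB(\varDelta,\varDelta)$ is invariant. By Lemma~\ref{lma:diagonal}, the pair $(\varDelta,\theta)$ defines a class $\nu\in L_n(\cS(T,\cA))$ with $a(\nu)=\sigma(\cW(X),\theta)$. By Lemmas~\ref{lma:locality}, \ref{lma:additive} and~\ref{lma:tate}, the maps $q_i$ give an equivalence
\[
\bigoplus_{i\in\Z}\colim_\tau\oK(\cA_\tau)[4i]\cong\colim_\tau\cL(\cA_\tau)\cong L(\cS(T,\cA)).
\]
Here $\oK(\cA_\tau)$ is $K_0(\cA_\tau)\otimes\Q$ in degree zero. So $\nu$ has components $\nu_i\in H_{n-4i}(T;K_0\otimes\Q)$, and they vanish unless $0\le i\le n/4$. Let $\kappa_i$ be the image of $\nu_i$ under $\colim_\tau\oK(\cA_\tau)\to\oK(\cW(X))$. Naturality of $q_i$ gives
\[
\sigma(\cW(X),\theta)=\sum_iq_i(\kappa_i).
\]

It remains to identify the $n$-cycle $\nu_0$. Its coefficient on an oriented $n$-simplex $\tau$ is the image of $\nu$ in the quotient term $L_n(\Bim(\Q),B[n])=\cL_0(\Z)$ of \eqref{eq:verdier}. This image is the signature of the rank one form $\langle\theta_\tau\rangle$, which equals $\theta_\tau$ by \eqref{eq:unit}. So $\nu_0=\theta$, and naturality of $\tr$ gives $\tr(\kappa_0)=\theta$.
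\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:modules}]
The functor $E_!$ sends the diagonal bimodule to the linear dual of $\hom(E,E)$. So the image of $\sigma(\cW(X),\theta)$ in $\cL_{4m}(\Q)=\Q$ is the signature in question. By Lemma~\ref{lma:tate}(2), we have $E(\kappa_i)=0$ for $i<m$. The remaining term is $q_m(E(\kappa_m))=\chi(E(\kappa_m))$. Take $\kappa=\kappa_m\in\oK_0(\cW(X))=K_0(\cW(X))\otimes\Q$.
\end{proof}

\subsection{Poincar\'e complexes}
We first recall how the classical constructions look in these terms. For a connected space $Y$, the category $\Perf C_\ast(\varOmega Y)$ is the colimit over $Y$ of the constant diagram $\Perf\Z$, and its Hochschild homology is the homology of the free loop space $LY$. So there are maps, natural in $Y$,
\[
H_j(Y;\Q)\xrightarrow{\ \alpha\ }\oK_j(C_\ast(\varOmega Y))\xrightarrow{\ \tr\ }H_j(LY;\Q)\xrightarrow{\ \mathrm{ev}\ }H_j(Y;\Q).
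\]
Here $\alpha$ is assembly and $c=\tr\circ\alpha$ is the inclusion of the constant loops. The composite of all three maps is the identity.

An element $g\in\pi$, viewed as an automorphism of the functor $\Z\to\Z\pi$, acts on the induced free bimodule as $(g,g)$. By naturality of $q_i$ it follows that
\begin{equation}\label{eq:assembly}
q_i\circ\alpha=\delta\circ A\quad\text{on }H_{n-4i}(B\pi;\Q).
\end{equation}

Put $\varLambda=C_\ast(\varOmega P)$. Let $f$ denote both $P\to B\pi$ and the induced map $\varLambda\to H_0(\varLambda)=\Z\pi$. The diagonal bimodule of $\varLambda$ is induced from the trivial local system along $P\to P\times P$, and the form $c[P]$ is induced by Poincar\'e duality. In particular $c[P]$ is a Calabi--Yau class. After applying $f_!$, we get the bimodule induced from $C_\ast(\widetilde P)$, with the form given by the image of $[P]$ under the equivariant diagonal. That complex and form define $\sigma(P)$, so
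\begin{equation}\label{eq:classical}
f_\ast\sigma(\varLambda,c[P])=\delta(\sigma(P)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Let $\dim X=2n'$, and transport the classes $\theta$ and $\kappa_i$ of Theorem~\ref{thm:signature} to $\varLambda$. Both $\varLambda[-n]$ and $\varLambda[-n']$ are equivalent to $D\varLambda$. Since $\varLambda$ is non-zero and bounded below, $n=n'$. So $\theta=z\cdot c[P]$ for an automorphism $z$ of the diagonal bimodule. On $H_0(\varLambda)$ it is multiplication by a central unit $z_0\in\Z\pi$.

The automorphism $z$ acts on the $(\Z\pi,\varLambda)$-bimodule $\Z\pi\otimes_\varLambda\varLambda=\Z\pi$. This bimodule is discrete and $\varLambda$ is connective, so the action is determined by its effect on $H_0$. Consequently $f_!z$ acts on $f_!\varLambda=\Z\pi\otimes_\varLambda\Z\pi$ as left multiplication by $z_0$. By symmetry it also acts as right multiplication by $z_0$.

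We will show in each case that $z_0=\pm1$. Replacing $\theta$ and the $\kappa_i$ by their negatives if necessary, we may then assume $z_0=1$. In that case $\theta$ and $c[P]$ induce the same form on $f_!\varLambda$. Theorem~\ref{thm:signature} and \eqref{eq:classical} then give
\begin{equation}\label{eq:key}
\delta(\sigma(P))=\sum_{i\ge0}q_i(f_\ast\kappa_i).
\end{equation}

\emph{Case (a).} The group $\pi$ is torsion-free and $\Z$ is regular, so the Farrell--Jones conjecture says that $B\pi_+\wedge K(\Z)\to K(\Z\pi)$ is an equivalence \cite{LR}. Hence $\alpha\colon H_\ast(B\pi;\Q)\to\oK_\ast(\Z\pi)$ is an isomorphism, with inverse $\mathrm{ev}\circ\tr$. Put $\ell_i=\mathrm{ev}(\tr\kappa_i)\in H_{n-4i}(P;\Q)$. Then
\begin{equation}\label{eq:ell}
f_\ast\kappa_i=\alpha(f_\ast\ell_i).
\end{equation}
Applying $\tr$ for $i=0$ gives the following identity in $\HH_n(\Q\pi)$:
\begin{equation}\label{eq:top}
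c(f_\ast\ell_0)=z_0\cdot c(f_\ast[P]).
\end{equation}

The center of $\Z\pi$ is supported on the subgroup of elements with finitely many conjugates. This subgroup is torsion-free, hence abelian, so its group ring has only trivial units. Thus $z_0=\pm g$ with $g$ central in $\pi$. If the center is trivial, then $g=1$. If $f_\ast[P]\neq0$, the right hand side of \eqref{eq:top} is a non-zero class in the component of $LB\pi$ belonging to $g$. The left hand side lies in the component of contractible loops, so again $g=1$.

So we may assume $z_0=1$, and \eqref{eq:top} gives $f_\ast\ell_0=f_\ast[P]$. Combining \eqref{eq:key}, \eqref{eq:ell} and \eqref{eq:assembly}, we get
\[
\delta(\sigma(P))=\delta A\Big([P]+\sum_{i>0}\ell_i\Big).
\]
By Lemma~\ref{lma:injective}, condition \eqref{eq:hirzebruch} holds.

\emph{Case (b).} Let $V$ and $V'$ be irreducible complex representations of $\pi$. The complex
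\[
V^\vee\otimes_{\Z\pi}f_!\varLambda\otimes_{\Z\pi}V'=C_\ast(P;\Hom(V,V'))
\]
has Euler characteristic $\chi(P)\dim V\dim V'\neq0$, so its homology is non-zero. On this homology, $f_!z$ acts both as the scalar by which $z_0$ acts on $V$ and as the scalar by which $z_0$ acts on $V'$. So $z_0$ acts by the same scalar on all irreducible representations. Being a unit of $\Z\pi$, it equals $\pm1$, and we may use \eqref{eq:key}.

Since $\chi(P)\neq0$, the dimension $n$ is even. By Lemma~\ref{lma:tate}(2), the class $f_\ast\kappa_i$ vanishes unless $n=4i$, and in that case it is a multiple of $[\Z\pi]$. So the right hand side of \eqref{eq:key} is $\delta A(\ell)$ for some $\ell\in H_0(P;\Q)$, where $\ell=0$ if $4$ does not divide $n$. Lemma~\ref{lma:injective} gives $\sigma(P)=A(\ell)$. Also $A[P]=0$, because $H_n(\pi;\Q)=0$. So \eqref{eq:hirzebruch} holds.

In both cases $s(P)$ is torsion by Lemma~\ref{lma:tso}.
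\end{proof}

\end{document}
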